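\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\Fit}{{\rm Fit}}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Flag-transitive generalised quadrangles of known order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Q$ be a finite thick generalised quadrangle of order $(s,t)$ with a flag-transitive group of automorphisms. A conjecture of Kantor asserts that $\Q$ is classical, or one of two sporadic examples up to duality. In this paper we prove the conjecture, with at most finitely many exceptions, for every order at which a generalised quadrangle is known to exist, and also whenever $s$ and $t$ are powers of the same integer. No primitivity hypothesis is imposed.
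\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a finite group with subgroups $A$ and $B$. The cosets of $A$ and $B$ are the points and lines of a flag-transitive geometry, and a bound on its diameter amounts to a factorisation of $G$. For instance, any two points are collinear if and only if $G=ABA$ (see \cite{HM}). In that case $A$ or $B$ has order at least $|G|^{1/3}$, which led Alavi and Burness \cite{AB} to determine the maximal subgroups of this size in the finite simple groups. Here we study the extremal geometries for the next factorisation, $G=ABAB$.

\begin{definition}
A \emph{generalised quadrangle} of \emph{order} $(s,t)$ is a point-line geometry with $s+1$ points on each line and $t+1$ lines through each point, whose incidence graph has diameter $4$ and girth $8$. We always assume that $s$ and $t$ are finite and at least $2$. The quadrangle is \emph{flag-transitive} if its automorphism group is transitive on incident point-line pairs.
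\end{definition}

The \emph{classical} quadrangles are the buildings of ${\rm PSp}_4(q)$, ${\rm U}_4(q)$ and ${\rm U}_5(q)$, with either class of vertices as points. Many non-classical families have been constructed, but up to duality every known example has order
\begin{equation}\label{e:known}
(q,q),\;\; (q,q^2),\;\; (q^2,q^3)\;\; \mbox{or}\;\; (q-1,q+1)
\end{equation}
for a prime power $q$. In 1991, Kantor \cite{Kantor} conjectured that, up to duality, there are only two non-classical flag-transitive generalised quadrangles: the unique one of order $(3,5)$, and the one of order $(15,17)$ arising from the Lunelli--Sce hyperoval.

The conjecture has been verified under stronger symmetry assumptions. The Moufang case follows from work of Fong and Seitz \cite{FS}, and the distance-transitive case is due to Buekenhout and Van Maldeghem \cite{BVM}. Bamberg, Li and Swartz \cite{BLS1,BLS2} settled the antiflag-transitive and locally $2$-transitive cases by reducing to the subgroups listed in \cite{AB}. Point-primitive groups of affine type are treated in \cite{BGPP}. Most recently, building on the reduction in \cite{BGMRS}, Burness, Feng and Lu \cite{BFL} proved the conjecture for groups that are primitive on both points and lines.

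Flag-transitivity alone gives much less to work with. The group might be soluble, and even if it is simple, the stabilisers need not be maximal. As far as we know, the conjecture has not been established, even asymptotically, for any of the four families in \eqref{e:known}. Our main results cover all four.

\begin{theorem}\label{t:main1}
There is an absolute constant $c$ with the following property. Let $\Q$ be a generalised quadrangle of order $(s,t)$, where $s,t \geqs c$ are powers of the same integer, and let $G$ be a flag-transitive group of automorphisms of $\Q$. Then $\Q$ is classical, and $G$ is almost simple with socle ${\rm PSp}_4(q)$, ${\rm U}_4(q)$ or ${\rm U}_5(q)$.
\end{theorem}

\begin{theorem}\label{t:main2}
There are only finitely many prime powers $q$ for which a flag-transitive generalised quadrangle of order $(q-1,q+1)$ exists.
\end{theorem}

\begin{corollary}\label{c:main}
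Kantor's conjecture holds for all but finitely many of the generalised quadrangles whose order appears in \eqref{e:known}.
\end{corollary}

\begin{remark}
Some comments on these statements are in order.
\begin{itemize}
\item[(a)] The integer in Theorem \ref{t:main1} is not assumed to be a prime power. In particular, the theorem applies to every sufficiently large quadrangle of order $(s,s)$ or $(s,s^2)$.
\item[(b)] A transitive pseudo-hyperoval gives a flag-transitive quadrangle of order $(2^h-1,2^h+1)$ (see \cite[Theorem 1.1]{BGPP}), so Theorem \ref{t:main2} shows that there are only finitely many of them. Those with an irreducible stabiliser are classified in \cite{BGPP}.
\item[(c)] We do not prove the full conjecture. Other orders are not treated, and we have not bounded the number of exceptions. The proofs depend on the Classification of Finite Simple Groups, but they need no computer calculations.
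\end{itemize}
\end{remark}

The proof of Theorem \ref{t:main1} occupies Sections \ref{s:prel}--\ref{s:lie}. Section \ref{s:prel} contains two arithmetic restrictions on automorphisms, and in Section \ref{s:normal} we use them to show that $G$ is almost simple, with socle $T$ of Lie type and bounded rank. Let $p$ be the characteristic of $T$, and let $R$ be a Sylow $p$-subgroup of a flag stabiliser in $T$. Then $N_G(R)$ is flag-transitive on the fixed structure of $R$, and the main idea in Section \ref{s:lie} is to apply the results on normal subgroups a second time, to this action. For most primes $p$ this shows that $R=O_p(N_T(R))$, so the Borel--Tits theorem can take the place of a list of maximal subgroups. Theorem \ref{t:main2} is proved in Section \ref{s:payne}.

We close the introduction with some notation. We write $m_r$ for the $r$-part of an integer $m$, $m_{r'}=m/m_r$, and $\Fit(G)$ for the Fitting subgroup of $G$. Both theorems are proved by considering an infinite sequence of counterexamples with $s \to \infty$, and we pass to subsequences without comment. We write $\alpha \preceq \beta$ if $\alpha \leqs \beta s^{o(1)}$, and $\alpha \approx \beta$ if $\alpha \preceq \beta \preceq \alpha$. A rational number is \emph{negligible} if its numerator and denominator are at most $s^{o(1)}$ in absolute value. Since $s^{1/2} \leqs t \leqs s^2$, these conventions are invariant under duality.

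\section{Preliminaries}\label{s:prel}

Let $\Q$ be a generalised quadrangle of order $(s,t)$ with points $\cP$, lines $\cL$ and flags $\cF$. We identify $\Q$ with its incidence graph, so a \emph{vertex} is a point or a line, and flags are edges. Every statement has a dual, which we use freely.

\subsection{Subquadrangles}

The following facts can be found in \cite[1.2.1--1.2.4, 1.4.1, 2.2.1]{PT}. As for $\Q$ itself, the parameters of a subquadrangle are required to be at least $2$.

\begin{lem}\label{l:basic}
\mbox{ }
\begin{itemize}
\item[{\rm (i)}] $|\cP|=(s+1)(st+1)$, $|\cL|=(t+1)(st+1)$ and $|\cF|=(t+1)|\cP|$. Moreover, $s \leqs t^2$, $t \leqs s^2$ and $s+t$ divides $t^2(t^2-1)$.
\item[{\rm (ii)}] If $t=s^2$ then any three pairwise non-collinear points are simultaneously collinear with exactly $s+1$ points.
\item[{\rm (iii)}] If $\Delta_1,\Delta_2$ are disjoint sets of pairwise non-collinear points, and each point of $\Delta_1$ is collinear with each point of $\Delta_2$, then $(|\Delta_1|-1)(|\Delta_2|-1) \leqs s^2$.
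\item[{\rm (iv)}] If $\Q'$ is a subquadrangle of order $(s',t')$ then $s'=s$ or $s't' \leqs s$. If $s'=s$, then each point outside $\Q'$ is collinear with $st'+1$ pairwise non-collinear points of $\Q'$.
\end{itemize}
\end{lem}

Call a set of vertices \emph{closed} if it contains the shortest path between any two of its members at distance at most $3$. The set $\Fix(H)$ of vertices fixed by a group $H$ of automorphisms is closed, and so is an intersection of closed sets. If $H$ is an $r$-group then the valency of a vertex in $\Fix(H)$ is congruent to its valency in $\Q$ modulo $r$.

It is well known that a closed set is one of the following: a set of pairwise non-collinear points or pairwise disjoint lines, a tree of radius at most $2$, a grid or dual grid, or a subquadrangle (see \cite[2.4.1]{PT} and \cite[Chapter 1]{VM}). Counting points in each case, as in \cite[Lemma 2.2]{BPP}, we obtain the next lemma.

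\begin{lem}\label{l:closed}
Let $\Sigma$ be a closed set.
\begin{itemize}
\item[{\rm (i)}] If $\Sigma$ contains a point and a line, then it is connected and contains a flag.
\item[{\rm (ii)}] If $\Sigma$ contains a cycle, and both a point and a line of valency at least $3$, then it is a subquadrangle.
\item[{\rm (iii)}] If $\Sigma \ne \Q$ then $\Sigma$ contains $O(|\cP|^{4/5})$ points.
\end{itemize}
\end{lem}

A subquadrangle of order $(s',t')$ is \emph{ideal} if $t'=t$.

\begin{lem}\label{l:ideal}
Let $\Q'$ be a proper ideal subquadrangle of order $(s',t)$. Then $s \geqs s't \geqs t^{3/2}$ and $\Q'$ has no proper ideal subquadrangle. If $H \leqs {\rm Aut}(\Q)$ fixes every vertex of $\Q'$, then $|H| \leqs t^{1/2}+1$.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{l:basic}(i),(iv), and two nested proper ideal subquadrangles would give $s>t^2$. Hence $\Fix(h)=\Q'$ for all $1 \ne h \in H$. If $\ell$ is a line outside $\Q'$, then its $|H|$ images all meet the same $s't+1$ pairwise disjoint lines of $\Q'$, so they are pairwise disjoint. The dual of Lemma \ref{l:basic}(iii) gives $(|H|-1)s't \leqs t^2$, and $s' \geqs t^{1/2}$.
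\end{proof}

The next argument is familiar in the setting of projective planes.

\begin{lem}\label{l:chain}
Every chain of subquadrangles of $\Q$ has length $O(\log\log s)$. Moreover, $|{\rm Aut}(\Q)| \leqs s^{O(\log\log s)}$, and every abelian subgroup of ${\rm Aut}(\Q)$ has order $s^{O(1)}$.
\end{lem}

\begin{proof}
A proper subquadrangle satisfies $s't' \leqs \max\{s,t\} \leqs (st)^{2/3}$. This proves the first claim, and it shows that a chain whose least member has at least $|\cP|^{1/6}$ points has bounded length. By Lemma \ref{l:closed}(ii), there are ten vertices whose pointwise stabiliser fixes a subquadrangle. Stabilising further vertices one at a time produces a chain of subquadrangles, and the second claim follows.

Let $H$ be abelian with $|H| \geqs |\cP|$. By Lemma \ref{l:closed}(iii) and the orbit-counting lemma, $H$ has $O(|\cP|^{4/5})$ orbits on $\cP$, so for large $s$ some orbit $y^H$ has length at least $|\cP|^{1/6}$. Since $H_y$ fixes this orbit pointwise, the above process applied to $H_y$ ends after a bounded number of steps.
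\end{proof}

\subsection{Benson's function}

Let $M$ be the point-line incidence matrix of $\Q$, and let $J$ denote an all-ones matrix. Counting walks of length $3$ gives
\begin{equation}\label{e:walk}
MM^{\top}M=(s+t)M+J.
\end{equation}
Thus $MM^{\top}$ has eigenvalues $(s+1)(t+1)$ (with multiplicity $1$), $s+t$ and $0$. Let $\chi$ be the integer-valued character of ${\rm Aut}(\Q)$ on the $(s+t)$-eigenspace. For an automorphism $g$, let $\theta(g)$ be the number of flags $(x,\ell)$ with $x^g \in \ell$. This number is unchanged under duality, and it is the trace of $gMM^{\top}$. This yields Benson's formula \cite{Benson}:
\begin{equation}\label{e:benson}
\theta(g)=(s+1)(t+1)+(s+t)\chi(g).
\end{equation}
In particular, $\theta(g)>0$ for all $g$ if $\gcd(s,t)>1$. Note that an involution $g$ with $\theta(g)>0$ fixes a vertex. We will often use the identity $(s+1)(t+1)=(s+t)+(st+1)$.

The following lemma is a standard application of Brauer's methods. For related results on point-regular groups, which go back to Ott, see \cite{NS}.

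\begin{lem}\label{l:proj}
Let $r$ be a prime not dividing $s+t$, and let $g$ be an $r$-element that fixes no flag. Then $\theta(g)=(s+1)(t+1)$ if $r$ divides $(s+1)(t+1)$, and $\theta(g)=st+1$ otherwise.
\end{lem}

\begin{proof}
By Lemma \ref{l:closed}(i) and duality, we may assume that $g$ fixes no point. Over the $r$-adic integers $\Z_r$, the permutation module on $\cP$ is a direct sum of transitive permutation modules for $\langle g \rangle$. These are indecomposable and $g$ has trace $0$ on each, so by the Krull--Schmidt theorem $g$ has trace $0$ on every direct summand. Consider the Fitting summand on which $MM^{\top}$ is invertible. Its character is $\chi$ in the first case and $1+\chi$ in the second, so the result follows from \eqref{e:benson}.
\end{proof}

Quadrangles of order $(2^h-1,2^h+1)$ can have involutions with no fixed vertex (compare \cite{PTV}). We need to know that this is impossible when $(s+t)_2=2$.

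\begin{lem}\label{l:inv}
If $s+t \equiv 2 \pmod{4}$ then every involution in ${\rm Aut}(\Q)$ fixes a vertex.
\end{lem}

\begin{proof}
Set $m=s+t$. Let $V$ be a free $\Z_2$-module of finite rank with an endomorphism $Z$ such that $Z^3=mZ$, and put $\bar{V}=V/2V$. We claim that
\begin{equation}\label{e:rank}
\tfrac{1}{2}\,{\rm rank}(Z)=\dim Z\bar{V}-\dim Z^2\bar{V}.
\end{equation}
The module $V/\ker Z$ is free over the discrete valuation ring $\Z_2[\sqrt{m}]$, so the left-hand side is the dimension of $V/(\ker Z+ZV)$ over $\mathbb{F}_2$. Now $Z$ maps this space onto $Z\bar{V}/Z^2\bar{V}$. If $Zv=Z^2v_1+mv_2$, then $Z^2v=Z^3(v_1+v_2)$ and so $v-Z(v_1+v_2) \in \ker Z^2=\ker Z$. The map is therefore injective, and the claim follows.

Suppose $g$ is an involution with no fixed vertex, and let $Z$ be the adjacency operator on $\Z_2$-valued functions on vertices. Let $V_{\pm}$ be the $\pm 1$-eigenspaces of $g$, and let $V_0$ consist of the functions in $V_+$ that sum to zero on $\cP$ and on $\cL$. By \eqref{e:walk}, we have $Z^3=mZ$ on $V_0$ and on $V_-$, and $\chi(g)$ is half the difference of the two ranks. Both $\bar{V}_+$ and $\bar{V}_-$ are the space of $g$-invariant $\mathbb{F}_2$-valued functions, and $\bar{V}_0$ has codimension $2$ in it. So in passing from $V_-$ to $V_0$, each dimension in \eqref{e:rank} drops by $0$, $1$ or $2$, and thus $|\chi(g)| \leqs 2$. But $\theta(g)=0$, so $\chi(g)=-(s+1)(t+1)/(s+t)<-2$, a contradiction.
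\end{proof}

\section{Normal subgroups}\label{s:normal}

For the rest of the paper, $G \leqs {\rm Aut}(\Q)$ is flag-transitive. Fix a flag $(x,\ell)$ and set $A=G_x$, $B=G_{\ell}$ and $C=A \cap B$. Then $|A:C|=t+1$, $|B:C|=s+1$ and $G=\langle A,B \rangle$.

Suppose $s=u^i$ and $t=u^j$ with $i<j$ coprime. By Lemma \ref{l:basic}(i), $u^{j-i}+1$ divides $u^{2j}-1$, so $j-i$ divides $j$ and thus $j=i+1$. The hypothesis in Theorem \ref{t:main1} therefore says that
\begin{equation}\label{e:hyp}
s=t, \;\; \mbox{or} \;\; \{s,t\}=\{u^i,u^{i+1}\} \mbox{ for some integers $u \geqs 2$, $i \geqs 1$.}
\end{equation}
Recall that $\gcd(u^i+1,u^j+1) \leqs 2$ if $i$ and $j$ have opposite parity, and that
\begin{equation}\label{e:lte}
(u^j+1)_r=(j(u+1))_r \;\; \mbox{if $j$ is odd and $r$ is a prime divisor of $u+1$.}
\end{equation}

\subsection{Abelian normal subgroups}

Let $N$ be a normal subgroup of $G$. Let $a$ be the number of lines in $\ell^N$ through $x$, and let $b$ be the number of points in $x^N$ on $\ell$. Then $a$ divides $t+1$, $b$ divides $s+1$, and we may define $\nu=|x^N|/b=|\ell^N|/a$.

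\begin{lem}\label{l:quot}
The number $\nu$ is an integer, and the following hold:
\begin{itemize}
\item[{\rm (i)}] Either $\nu=st+1$, or $ab$ divides both $\nu$ and $s+t$.
\item[{\rm (ii)}] $\nu \equiv 1$ modulo $\gcd(s,t)$.
\item[{\rm (iii)}] $\nu \geqs t(b-1)+1$ and $\nu \geqs s(a-1)+1$.
\item[{\rm (iv)}] If $ab=1$ then each $1 \ne g \in N$ fixes no vertex and satisfies $\theta(g)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\bar{M}$ be the $(0,1)$-matrix recording incidence between the $N$-orbits on points and on lines. Counting walks of length $3$ from a point to an orbit of lines, \eqref{e:walk} gives
$$ab\,\bar{M}\bar{M}^{\top}\bar{M}=(s+t)\bar{M}+\nu J,$$
so $\nu$ is an integer. If $\bar{M}=J$ then $(s+1)(t+1)=s+t+\nu$. Otherwise, a zero entry and a nonzero entry of $\bar{M}$ give the second alternative in (i).

Next, the average of $\theta$ over $N$ is $|\cF|b|N_x|/|N|=|\cF|/\nu$. By \eqref{e:benson}, this is an integer congruent to $1$ modulo $\gcd(s,t)$, and so is $|\cF|$. This proves (ii). For (iii), each of the $b$ points of $x^N$ on $\ell$ is collinear with $t(b-1)$ points of $x^N$ off $\ell$, and these are all distinct. Finally, if $ab=1$ then $N_x=N_{\ell}$ is normal in $\langle A,B \rangle=G$, so it is trivial and (iv) follows.
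\end{proof}

\begin{lem}\label{l:two}
Suppose $N$ is an elementary abelian $2$-group, $(a,b)=(1,2)$ and every element of $N$ fixes a vertex. If $s$ is sufficiently large, then $2\nu-1$ divides $|\cL|$.
\end{lem}

\begin{proof}
Since $a=1$, an element of $N$ fixes every line through each of its fixed points, and the orbits of $N_{\ell}$ on the points of $\ell$ have length $2$. If $|N_{\ell}| \geqs 4$ then some $1 \ne g \in N_{\ell}$ fixes at least $(s+1)/3$ points of $\ell$, by the orbit-counting lemma. As $s+1$ is even, every vertex of $\Fix(g)$ has valency at least $2$. So $\Fix(g)$ is an ideal subquadrangle, and it violates Lemma \ref{l:ideal}. Therefore $|N_{\ell}|=2$ and $|N|=2\nu$. Every involution in $N$ fixes a line, so these $2\nu-1$ involutions form a single $G$-orbit, whose length divides $|G:B|$.
\end{proof}

\begin{prop}\label{p:fit}
\mbox{ }
\begin{itemize}
\item[{\rm (i)}] If $r$ is a prime not dividing $s+t$, then $O_r(G)=1$.
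\item[{\rm (ii)}] If $s \equiv t \equiv \pm 1 \pmod{4}$ and $s$ is sufficiently large, then $O_2(G)=1$.
\item[{\rm (iii)}] If \eqref{e:hyp} holds and $s$ is sufficiently large, then $\Fit(G)=1$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose $N \ne 1$ is an elementary abelian normal $r$-subgroup, with $r=2$ in (ii). Then $a$, $b$ and $\nu$ are powers of $r$. If $ab=1$ then Lemma \ref{l:quot}(iv) contradicts Lemma \ref{l:proj}, Lemma \ref{l:inv} or \eqref{e:benson} in the respective cases. So $r$ divides $(s+1)(t+1)$. By Lemma \ref{l:quot}(i), we have $\nu>1$, and $r$ divides one of $st+1$ and $s+t$, hence both. This proves (i).

In (ii) we have $st+1 \equiv s+t \equiv 2 \pmod{4}$, so $ab=2$ and we may assume that $(a,b)=(1,2)$. Now $\nu \geqs t+1$, $\nu$ divides $|\cL|$ and $2\nu$ divides $|\cP|$. Hence $\nu \in \{t+1,2t+2\}$ and $s+1=j(t+1)$ for an integer $j$ with $1 \leqs j<t$. By Lemmas \ref{l:inv} and \ref{l:two}, $2\nu-1$ divides $st+1$. Since
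$$4(st+1) \equiv 6-j \pmod{2t+1}, \qquad 16(st+1) \equiv 28-3j \pmod{4t+3},$$
we deduce that $j=6$. Then $s+t=7t+5$ divides $t^2(t^2-1)$, so it divides $600$. This is false for large $s$.

Finally, consider (iii). If $s=t$ then $r=2$ and (ii) applies, so assume $(s,t)=(u^i,u^{i+1})$. Then $r$ divides $u+1$. As $\nu$ divides $|\cP|$ and $|\cL|$, it divides $2(st+1)$, and hence it divides $2(2i+1)(u+1)$ by \eqref{e:lte}. But $\nu \equiv 1 \pmod{u^i}$, so $i=1$ because $s$ is large. The integer $6(u+1)/\nu$ is at most $6$ and congruent to $6$ modulo $u$, so $\nu=u+1$. Now Lemma \ref{l:quot}(iii) gives $(a,b)=(2,1)$. By the dual of Lemma \ref{l:two}, $2u+1$ divides $(u+1)(u^3+1)$, so it divides $7$. This is a contradiction.
\end{proof}

\subsection{The socle}

Let $S$ be the socle of $G$.

\begin{lem}\label{l:socle}
Suppose $\gcd(s,t)>1$ and $\Fit(G)=1$, and write $S=T_1 \times \cdots \times T_m$ with each $T_i$ simple. Then $|g^G| \succeq s^{1/2}$ for all $1 \ne g \in G$, $|T_i| \succeq s^{1/2}$ for all $i$, and $|G:S|$ is negligible.
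\end{lem}

\begin{proof}
Since $\theta(g)>0$, flag-transitivity gives $|g^G|\theta(g) \geqs |\cF|$. By Lemma \ref{l:closed}(iii), we have $\theta(g) \leqs |\cP|+O(t|\cP|^{4/5})$, and the first claim follows. Taking $g \in T_i$ and noting that $m \leqs \log_2|G|$, Lemma \ref{l:chain} yields $|T_i| \succeq s^{1/2}$, and then $m=O(\log\log s)$. The last claim holds because $|G:S| \leqs m!\prod_i|{\rm Out}(T_i)|$ and $|{\rm Out}(T_i)|=O(\log|T_i|)$.
\end{proof}

The use of commuting elements in the next proof is in the spirit of \cite{BGMRS,SVM}.

\begin{prop}\label{p:as}
If \eqref{e:hyp} holds and $s$ is sufficiently large, then $G$ is almost simple.
\end{prop}

\begin{proof}
By Proposition \ref{p:fit}(iii), Lemma \ref{l:socle} applies. Suppose $m \geqs 2$. The largest divisor of $st+1$ coprime to $s+t$ is $\succeq s$ (use \eqref{e:lte} if $s \ne t$), so it does not divide $|G:S|$. Hence there is a prime $r$ not dividing $s+t$ such that $(st+1)_r>|G:S|_r$. Then $s,t \not\equiv 0,\pm 1 \pmod{r}$, and $r$ divides the length of every $S$-orbit on vertices.

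Say that $g$ is \emph{active} at a flag $(y,\ell')$ if $y^g \in \ell'$ and $g$ does not fix the flag. There are three kinds of active element, according to whether $g$ fixes $y$, fixes $\ell'$, or fixes neither. Commuting elements $g,h$ that are active at the same flag are of the same kind. Indeed, if $g$ fixes $y$ and $h$ does not, then $g$ fixes $y^h$ and hence $\ell'$. Similarly, if $g$ fixes $\ell'$ and $h$ does not, then $g$ fixes $(\ell')^{h^{-1}}$ and hence $y$.

Say that $T_i$ is active at a flag if one of its elements is. An involution in $T_i$ fixes a vertex, so it is active of the first or second kind at some flag. By flag-transitivity, the number of active factors is the same at every flag.

First assume that this number is at least $2$. Then all active elements of the factors are of the same kind, at all flags, and by duality we may assume that it is the second kind. That is,
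\begin{equation}\label{e:kind}
\mbox{if $g \in T_i$ and both $y$ and $y^g$ lie on $\ell'$, then $g$ fixes $\ell'$.}
\end{equation}
Let $g \in T_i$ be an $r$-element, and let $\Q'$ be a $g$-invariant subquadrangle whose order is congruent to $(s,t)$ modulo $r$. By Lemma \ref{l:proj} (applied to $\Q'$) and \eqref{e:kind}, $g$ fixes a line of $\Q'$, and hence a flag. Using \eqref{e:kind} again, $\Fix(g) \cap \Q'$ is an ideal subquadrangle of $\Q'$, with order congruent to $(s,t)$.

Let $P=P_1 \times \cdots \times P_m$ be a Sylow $r$-subgroup of $S$, and choose $1 \ne z \in Z(P_j)$ for some $j$. Then $\Q'=\Fix(z)$ is a proper ideal subquadrangle of $\Q$, and it is $P$-invariant. By Lemma \ref{l:ideal}, every element of every $P_i$ acts trivially on $\Q'$. So $P$ fixes a point, contrary to the choice of $r$.

Now assume that exactly one factor is active at each flag, and colour the flag by this factor. Every colour occurs, so $G$ permutes the $T_i$ transitively. The colours that occur at a given vertex occur there equally often. By connectivity and duality, we may assume that at least two colours occur at each line.

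If $1 \ne g \in T_1$ fixes a vertex, then it fixes every flag at that vertex whose colour is not $T_1$. So if $g$ fixes a line, then by following such flags we see that $\Fix(g)$ is a subquadrangle with $s'+1 \geqs (s+1)/2$ and $t'+1 \geqs (t+1)/2$. This contradicts Lemma \ref{l:basic}(iv), so each $T_i$ is semiregular on lines. Let $g \in T_1$ have order $r$. Then $\theta(g)=st+1$ by Lemma \ref{l:proj}, and $T_2$ acts semiregularly on the flags counted by $\theta(g)$. Thus $|T_2|$ divides $st+1$. In particular, $4$ divides $st+1$, so $s \ne t$. Then one of $s+1$ and $t+1$ equals $u^j+1$ with $j$ even. Its odd part is coprime to $st+1$, and hence to $|S|$, so it divides $|G:S|$. This contradicts Lemma \ref{l:socle}.
\end{proof}

\begin{prop}\label{p:rank}
If \eqref{e:hyp} holds and $s$ is sufficiently large, then $S$ is a simple group of Lie type of bounded rank, and $|S| \leqs s^{O(1)}$.
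\end{prop}

\begin{proof}
By Lemmas \ref{l:chain} and \ref{l:socle}, we have $|H| \leqs |g^G|^{O(1)}$ for every abelian subgroup $H$ and every $g \ne 1$. If $S=A_d$, this fails for a $3$-cycle $g$ and $|H|=3^{\lfloor d/3 \rfloor}$. If $S$ is classical of dimension $d$ over $\mathbb{F}_q$, then a long root element has $q^{O(d)}$ conjugates, and there is an abelian unipotent subgroup of order at least $q^{\delta d^2}$ for an absolute constant $\delta>0$. So $d$ is bounded. The last claim follows by taking $H$ to be a maximal torus.
\end{proof}

\section{Groups of Lie type}\label{s:lie}

In this section we complete the proof of Theorem \ref{t:main1}. By Proposition \ref{p:rank}, we may assume that the socle $T$ of $G$ has a fixed Lie type, in characteristic $p$ (which may vary), and that $|G:T|$ is negligible.

\subsection{Preliminaries}

Let $k$ be the rank of the ambient algebraic group and let $n$ be its number of positive roots. Define $q$ by $|T|_p=q^n$, so for Suzuki and Ree groups $q^2$ is an odd power of $p$. The ratio $\log q/\log s$ is bounded above and away from zero. Maximal tori have order $\approx q^k$, and $|T|_{p'}$ is a divisor of $\Psi(q)$ with bounded cofactor, where $\Psi \in \Z[X]$ is a fixed product of cyclotomic polynomials of degree $n+k$.

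We will use the fact that a nilpotent $p'$-subgroup of $T$ normalises a Frobenius-stable maximal torus of the algebraic group \cite[Theorem 25.16]{MT}.

\begin{lem}\label{l:lp}
Let $K$ be a subgroup of $T$.
\begin{itemize}
\item[{\rm (i)}] If $K$ is a $p'$-group, then a subgroup of bounded index in $K$ lies in a maximal torus.
\item[{\rm (ii)}] $|T:K| \preceq |T:K|_p^3\,|O_p(K)|^2$.
\item[{\rm (iii)}] If $K$ has an abelian $p'$-subgroup of order $\approx q^k$, then $|T:K| \preceq |T:K|_p^2\,|O_p(K)|$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from Jordan's theorem and the fact just quoted. By the theorem of Larsen and Pink \cite[Theorem 0.2]{LP}, $K$ has normal subgroups $K_3 \leqs K_2 \leqs K_1$ such that $|K:K_1|$ is bounded, $K_3$ is a $p$-group, $K_2/K_3$ is an abelian $p'$-group, and $K_1/K_2$ is a direct product of simple groups $S_i$ of Lie type in characteristic $p$. Since $K$ is linear of bounded degree, the number of $S_i$ and their ranks are bounded.

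Define $q_i$ and $k_i$ for $S_i$ as above, and set $\kappa=\prod_i q_i^{k_i}$ and $e=|T:K|_p|O_p(K)|$. A Sylow $p$-subgroup $Y$ of $K_1/K_2$ satisfies $|Y| \succeq q^n/e$, and $|K|_{p'} \approx |Y|\kappa|K_2/K_3|$. Apart from a few groups over the smallest fields, the abelianisation of a Sylow $p$-subgroup of $S_i$ has order $q_i^{k_i}$, and similarly for $T$ (see \cite{Howlett}). As $Y$ is a section of a Sylow $p$-subgroup of $T$, we get
$$\kappa \approx |Y|/|[Y,Y]| \geqs |Y|/q^{n-k} \succeq q^k/e.$$
Hence $|K|_{p'} \succeq q^{n+k}/e^2$, which is (ii). In (iii), applying (i) to each $S_i$ gives $\kappa|K_2/K_3| \succeq q^k$, so $|K|_{p'} \succeq q^{n+k}/e$.
\end{proof}

Write $A_0$, $B_0$ and $C_0$ for the intersections of $A$, $B$ and $C$ with $T$, and let $R$ be a Sylow $p$-subgroup of $C_0$. By Sylow's theorem, $N_G(R)$ is transitive on the flags in $\Fix(R)$. If $p$ does not divide $st$, then no vertex of $\Fix(R)$ has valency $1$, so $\Fix(R)$ contains a cycle.

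\begin{lem}\label{l:star}
Suppose $p$ does not divide $st$. Then $R$ has a subgroup $R^*$ that fixes at least three points of $\ell$, with $|R:R^*| \leqs s$. If $(s+1)_p \geqs s^{\e}$ for a fixed $\e>0$, then we can take $|R:R^*| \leqs 2$.
\end{lem}

\begin{proof}
The first claim is clear, since $R$ fixes two points of $\ell$. For the second, take $R^*=R$ if $p$ is odd. If $p=2$ then $R$ has index $4$ in a $2$-subgroup of $B_0$, so $x$ lies in an $R$-invariant set of four points of $\ell$. Let $R^*$ be the kernel of $R$ on this set.
\end{proof}

\begin{lem}\label{l:rad}
Suppose $p$ does not divide $st$, and $(t+1)_p$ is negligible. Then $|O_p(A_0)| \preceq |R:R^*|\,t^{1/2}$. If $s<t^{3/2}$ then $|O_p(A_0)| \preceq |R:R^*|$.
\end{lem}

\begin{proof}
The group $V=O_p(A_0)$ is normal in $A$, so its orbits on the lines through $x$ have a common length $e$, which is negligible. Since $V \cap C \leqs R$, the subgroup $H=V \cap R^*$ has index at most $e|R:R^*|$ in $V$. By the orbit-counting lemma, at least $|H|/2e$ elements of $H$ fix at least $(t+1)/2e$ lines through $x$. By Lemma \ref{l:closed}(ii), such an element fixes a subquadrangle with $t' \approx t$. Then $s't'>t$, so $t'=t$. Therefore the kernel of $H$ on the lines through $x$ has index at most $2e$. This kernel fixes an ideal subquadrangle, and we apply Lemma \ref{l:ideal}.
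\end{proof}

\begin{lem}\label{l:big}
If $p$ does not divide $st$, then $|\cF|_p \geqs s^{\e}$ for some fixed $\e>0$.
\end{lem}

\begin{proof}
If not, we may assume that $|\cF|_p$ is negligible and $s \leqs t$. Lemmas \ref{l:star} and \ref{l:rad} give $|O_p(A_0)| \preceq s$. Then $s^2t \approx |T:A_0| \preceq s^2$ by Lemma \ref{l:lp}(ii), which is absurd.
\end{proof}

By \eqref{e:hyp}, one of the following holds:
\begin{itemize}
\item[(I)] $p$ divides both $s$ and $t$;
\item[(II)] $s \ne t$ and $p$ divides $u+1$;
\item[(III)] $p$ does not divide $st(s+t)$, or $p=2$ and $s=t$ is odd.
\end{itemize}
We will show that $\Q$ is classical in case (I), and that the other two cases do not arise.

\subsection{Case (I)}

\begin{prop}\label{p:I}
In case (I), the conclusion of Theorem \ref{t:main1} holds.
\end{prop}

\begin{proof}
Here $p$ does not divide $|\cF|$, so $R$ is a Sylow $p$-subgroup of $T$. By the Bruhat decomposition, the group $A_1=O^{p'}(A_0)$ is generated by $R$ and its conjugates under certain monomial elements, so it is normalised by the Borel subgroup $N_T(R)$. Hence $N_T(A_1)$ is a proper standard parabolic subgroup $P_I$, with $A_1=O^{p'}(P_I) \leqs A_0 \leqs P_I$. Define $B_1$ and $P_J$ similarly.

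If $\Fix(R)$ contains a cycle, then it is a subquadrangle because all its valencies are congruent to $1$ modulo $p$. By duality assume $s \leqs t$. The nontrivial group $O_p(P_I) \leqs R$ is normal in $A$, so it fixes an ideal subquadrangle, contrary to Lemma \ref{l:ideal}. Thus $\Fix(R)$ is a tree with an edge-transitive group, so it is a star. Dropping the condition $s \leqs t$, we may assume that $N_G(R) \leqs A$. In particular, $A_0=P_I$.

By the Frattini argument, $B=B_1N_B(R)=B_1C$, so $B_1$ is transitive on the points of $\ell$. If $g \in N_G(R)$ normalises $B_1$, then $B_1$ fixes the lines $\ell$ and $\ell^g$ through $x$, so $\ell^g=\ell$. It follows that $B_0=P_J$, and that $R$ fixes at most $2^k$ lines. So the number $e$ of $A_0$-orbits on the lines through $x$ is bounded, and
$$s+1=|P_J:P_{I \cap J}|, \qquad t+1=e|P_I:P_{I \cap J}|.$$
Both indices are congruent to $1$ modulo a $p$-power $q_0 \geqs q$. As $s$ divides $t^2$, we see that $q_0$ divides $(e-1)^2$, so $e=1$. Therefore $T=\langle P_I,P_J \rangle$ is flag-transitive.

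Let $W$ be the Weyl group of the $BN$-pair of $T$. If $\alpha \in I \setminus J$ and $\beta \in J \setminus I$, then the product of the corresponding reflections has order at least $4$, because $\Q$ has girth $8$. The Coxeter diagram has at most one such bond, so $I$ omits only $\beta$, and $J$ omits only $\alpha$. Every point is within distance $3$ of $\ell$, so $T=P_IP_JP_IP_J$ and hence $W=W_IW_JW_IW_J$. Writing $s_1+1=|W_J:W_{I \cap J}|$ and $t_1+1=|W_I:W_{I \cap J}|$, we obtain
$$|W:W_{I \cap J}| \leqs (s_1+1)(t_1+1)(s_1t_1+1).$$
For $W$ of type $B_m$ this reads $2^mm \leqs 2m^2$, for type $F_4$ it reads $288 \leqs 45$, and for dihedral $W$ it reads $|W| \leqs 8$. So $W$ has type $B_2$, and $\Q$ is the building of $T={\rm PSp}_4(q)$, ${\rm U}_4(q)$ or ${\rm U}_5(q)$.
\end{proof}

\subsection{Case (II)}

By duality, we may assume that $s=u^i$ and $t=u^j$, where $i$ is odd and $j=i \pm 1$. Put $\s=(u+1)_p$. Then $(t+1)_p \leqs 2$, and \eqref{e:lte} gives $(s+1)_p \approx (st+1)_p \approx \s$. By Lemma \ref{l:big}, $\s \geqs s^{\e}$ for some fixed $\e>0$, so we may assume that $i$ and $j$ are fixed.

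\begin{lem}\label{l:II}
We have $(i,j)=(1,2)$ or $(3,2)$, and $\s \approx u$.
\end{lem}

\begin{proof}
By Lemmas \ref{l:star} and \ref{l:rad}, $|O_p(A_0)|$ is negligible unless $(i,j)=(3,2)$, in which case $|O_p(A_0)| \preceq u$. Since $|T:A_0|_p \approx \s^2$, Lemma \ref{l:lp}(ii) gives
$$u^{2i+j} \approx |T:A_0| \preceq \s^6|O_p(A_0)|^2.$$
If $i \geqs 3$, this forces $(i,j)=(3,2)$ and $\s \approx u$.

Now assume $(s,t)=(u,u^2)$, and let $w_0$ be the order of the Weyl group of the ambient algebraic group. Choose an odd prime $r$ with $(t+1)_r>(w_0|G:T|)_r$. Then $r \ne p$ and $|\cP| \equiv 2 \pmod{r}$. A Sylow $r$-subgroup of $T$ has a subgroup $P$, of index dividing $w_0$, that lies in a maximal torus $D$ of $T$. By the choice of $r$ we have $|P|>|C_0|_r$, so $P$ fixes no flag. But $P$ fixes a point, so it fixes no line, and its fixed points are pairwise non-collinear. If there were three of them, then Lemma \ref{l:basic}(ii) would give a fixed point collinear with all three, since $r$ does not divide $s+1$. So $P$ fixes one or two points, and a subgroup of index at most $2$ in $D$ fixes a point. Lemma \ref{l:lp}(iii) now gives $u^4 \preceq \s^4$.
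\end{proof}

\begin{prop}\label{p:II}
Case (II) does not arise.
\end{prop}

\begin{proof}
By Lemma \ref{l:II}, $w=(u+1)/\s$ is negligible, and both $u^2+1$ and $u^2-u+1$ divide $|G|$. Their $p$-parts are at most $3$. Fix a multiple $d$ of $24$ such that $\Psi$ divides a power of $X^d-1$. Then there is a fixed $\delta>0$ such that
$$m_1=\gcd(u^2+1,q^d-1) \geqs q^{\delta}, \qquad m_2=\gcd(u^2-u+1,q^d-1) \geqs q^{\delta}.$$
By Dirichlet's approximation theorem, there are integers $\alpha,\beta$, with $\alpha \geqs 1$ bounded, such that $\lambda=\s^{\alpha d}/q^{\beta d}$ lies between $q^{-\delta/2}$ and $q^{\delta/2}$. Note that $\lambda$ is an integral power of $p$. Since $(u+1)^2 \equiv 2u \pmod{m_1}$ and $(u+1)^2 \equiv 3u \pmod{m_2}$, and $u^{12} \equiv 1$ modulo both, we get
$$\lambda w^{\alpha d} \equiv 2^{\alpha d/2} \pmod{m_1}, \qquad \lambda w^{\alpha d} \equiv 3^{\alpha d/2} \pmod{m_2}.$$
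After clearing denominators, all the terms here are $\preceq q^{\delta/2}$. So both congruences are equalities, which is impossible.
\end{proof}

\subsection{Case (III)}

Set $\Q'=\Fix(R)$. Our first goal is to show that $R=1$.

\begin{lem}\label{l:radical}
$\Q'$ is a subquadrangle, and $R=O_p(N_T(R))$.
\end{lem}

\begin{proof}
It suffices to show that $\Q'$ is a subquadrangle and that the flag-transitive group induced on it by $N_G(R)$ has no nontrivial normal $p$-subgroup. For then $O_p(N_T(R)) \leqs C_0$, and the result follows. Let $t'+1$ and $s'+1$ be the valencies of $x$ and $\ell$ in $\Q'$.

Suppose $p$ does not divide $st(s+t)$, so $p$ is odd. If $s \equiv 1 \pmod{p}$ then $|\cF| \equiv 2(s+t)^2 \not\equiv 0$, contrary to Lemma \ref{l:big}. So $s,t \not\equiv 0,1 \pmod{p}$, and $\Q'$ is a subquadrangle with $s'+t' \not\equiv 0 \pmod{p}$. Now apply Proposition \ref{p:fit}(i).

Next suppose $p=2$ and $s=t$ is odd. By Lemma \ref{l:big}, $(s+1)_2 \geqs s^{\e}$ for some fixed $\e>0$, so we can choose $R^*$ of index at most $2$ in $R$. Let $Y$ be a Sylow $2$-subgroup of $A_0$ containing $R$. Then $Y_{\ell}=R$ and $|Y:R| \succeq s^{\e}$. We claim that $|N_Y(R):R| \to \infty$.

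Suppose instead that $|N_Y(R):R| \leqs c_0$ for a constant $c_0$. Let $(Z_j)$ be the upper central series of $Y$, which has length at most $n$. Set $R_j=RZ_j$ and $m_j=|R_j:R|$. Then $R_j$ is normal in $R_{j+1}$, so its orbits on $\Omega=\ell^{R_{j+1}}$ have length $m_j$. Starting from $R^*$, repeatedly pass to the stabiliser of a line in $\Omega$ that is not yet fixed. Each step has index at most $m_j$. By Lemma \ref{l:closed}(ii), the fixed structures obtained after each step form a strictly increasing chain of subquadrangles. So by Lemma \ref{l:chain}, the group $R_j^{\Omega}$ induced on $\Omega$ has order at most $2m_j^{h}$, where $h=O(\log\log s)$.

The $R_{j+1}$-conjugates of $R$ give at least $m_{j+1}/c_0$ distinct subgroups of $R_j^{\Omega}$, and a group of order $2^d$ has at most $2^{d^2}$ subgroups. Hence
$$\log_2m_{j+1} \leqs \log_2c_0+(1+h\log_2m_j)^2.$$
Since $m_0=1$, we get $\log_2|Y:R| \leqs (\log\log s)^{O(1)}$. This contradiction proves the claim.

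The group $N_Y(R)/R$ is semiregular on the lines of $\Q'$ through $x$, so $(t'+1)_2 \to \infty$. Dually, $(s'+1)_2 \to \infty$. Thus $\Q'$ is a subquadrangle to which Proposition \ref{p:fit}(ii) applies.
\end{proof}

\begin{lem}\label{l:R}
We have $R=1$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{l:radical} and the Borel--Tits theorem \cite[Section 3.1]{GLS}, $P=N_T(R)$ is a parabolic subgroup with unipotent radical $R$. In particular, $|G:N_G(R)| \approx |R|$. Let $\cP'$ be the point set of $\Q'$. No nontrivial $p$-element of $P/R$ fixes a flag of $\Q'$. By Lemma \ref{l:big}, $R$ is not a Sylow subgroup of $T$, so $|P:R|_p \geqs q$ and $\Q'$ has at least $q$ flags. Therefore $|G:T|=|\cP'|^{o(1)}$, and thus $|x^P|=|\cP'|^{1-o(1)}$.

The images of $\cP'$ under $G$ cover $\cP$, so $|R| \succeq |\cP|/|\cP'|$. If $\Q'$ were ideal, Lemma \ref{l:ideal} would give both $|\cP|/|\cP'| \succeq t^2$ and $|R| \leqs t^{1/2}+1$. So $\Q'$ is not ideal, and there exists $g \in A$ such that $R^g$ moves $\ell$.

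By \cite[Proposition 2.8.9]{Carter}, $P$ has a Levi complement $L$ such that $L \cap P^g$ is a parabolic subgroup of $L$ with unipotent radical $L \cap R^g$. If $L \leqs P^g$, then $R^g$ fixes every point of $x^L=x^P$. This contradicts Lemma \ref{l:closed}(iii) for the proper closed subset $\Fix(R^g) \cap \Q'$ of $\Q'$. So $L \cap R^g$ is the unipotent radical of a proper parabolic subgroup of $L$, and it fixes $x$.

Now $O^{p'}(P/R)$ is a commuting product of quasisimple groups of Lie type. We have shown that one of them, say $S_1$, has a proper parabolic subgroup whose unipotent radical $U_1$ fixes $x$. Dually, we obtain $U_2 \leqs S_2$ fixing $\ell$. If $S_1 \ne S_2$ then $U_1$ fixes each point of $x^{U_2}$. These are two or more points of $\ell$, so $U_1$ fixes the flag $(x,\ell)$. If $S_1=S_2$ then $U_1$ and a conjugate of $U_2$ share a root subgroup, which fixes a point and a line of $\Q'$, and hence a flag. In both cases we have a contradiction.
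\end{proof}

So $C_0$ is a $p'$-group, $q^n$ divides $|\cF|$ and $|\cF|_p \approx q^n$. The next three lemmas eliminate the remaining possibilities. Throughout, we set $f=2|G:T|$, which is negligible.

\begin{lem}\label{l:none}
The prime $p$ divides $(s+1)(t+1)$.
\end{lem}

\begin{proof}
Suppose not. Then $q^n$ divides $st+1$, and $A_0$ and $B_0$ are $p'$-groups. By Lemma \ref{l:lp}(i),
\begin{equation}\label{e:four}
q^{2n+k} \approx |G| \approx |A|^2|B|^2/|C|^3 \preceq q^{4k}.
\end{equation}
Hence $2n \leqs 3k$, so $T={\rm L}_2(q)$, ${\rm L}_3(q)$ or ${\rm U}_3(q)$.

Suppose $T={\rm L}_2(q)$. By Dickson's list of subgroups, $A_0$ and $B_0$ are cyclic or dihedral. A cyclic subgroup of $C_0$ of order greater than $2$ would be characteristic in both, and so normal in $G$. Thus $|C_0| \leqs 4$ and $st \approx q^{3/2}$. Write $t+1=f(q+\e_1)/y$ and $s+1=f(q+\e_2)/z$, where $\e_i=\pm 1$ and $y,z$ are positive integers, so $yz \approx q^{1/2}$. Modulo $q$, we have
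$$0 \equiv 2yz(st+1) \equiv (2y-f\e_1)(2z-f\e_2)+f^2\e_1\e_2.$$
The right-hand side is less than $q$ in absolute value, so it is zero. Then $y$ and $z$ are negligible, a contradiction.

In the other two cases, set $\e=1$ and $\e=-1$ respectively. By \eqref{e:four}, $|A| \approx |B| \approx q^2$ and $|C|$ is negligible. So $t+1=\xi_1\tau_1(q)$ and $s+1=\xi_2\tau_2(q)$, where the $\xi_i$ are negligible positive rationals and each $\tau_i$ is one of $(X-\e)^2$, $X^2-1$ and $X^2+\e X+1$. Write $\xi_i\tau_i-1=\xi_iX^2+\xi_ib_iX+c_i$. Since $q^3$ divides $st+1$, the three lowest coefficients of $(\xi_1\tau_1-1)(\xi_2\tau_2-1)+1$, being negligible, must vanish:
$$c_1c_2=-1, \qquad \xi_1b_1c_2+\xi_2b_2c_1=0, \qquad \xi_1c_2+\xi_2c_1+\xi_1\xi_2b_1b_2=0.$$
By the first two equations, $b_1$ and $b_2$ are both zero or have the same sign, so $\tau_1=\tau_2$. If $b_1=0$ then $c_1,c_2<0$, contrary to the first equation. If $b_1 \ne 0$ then the last two equations are incompatible.
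\end{proof}

\begin{lem}\label{l:one}
We have $s=t$.
\end{lem}

\begin{proof}
Suppose $s \ne t$, so $p$ is odd and does not divide $s+t$. By Lemma \ref{l:none} and duality, we may assume that $p$ divides $t+1$. Then $p$ does not divide $|\cP|$, and $q^n$ divides $t+1$. Hence
$$q^{2n} \preceq t^2 \leqs s^2t \approx |\cP| \preceq q^{n+k}.$$
So $T={\rm L}_2(q)$ and $t \approx s^2 \approx q$. By \eqref{e:hyp} we have $t=s^2$, so $s^2+1=\xi q$ for a negligible integer $\xi$. Now $s^2-s+1$ divides $|\cP|$, and hence it divides $f(q^2-1)$. But $\xi^2(q^2-1) \equiv s-1-\xi^2$ modulo $s^2-s+1$, and $0<f(s-1-\xi^2)<s^2-s+1$. This is a contradiction.
\end{proof}

\begin{lem}\label{l:both}
Case (III) does not arise.
\end{lem}

\begin{proof}
By Lemmas \ref{l:none} and \ref{l:one}, $s=t$ and $\s=(s+1)_p \approx q^{n/2}$. The Sylow $p$-subgroups of $A_0$ and $B_0$ have order $\approx \s$. By Lemma \ref{l:closed}(i), no nontrivial $p$-element of $A_0$ is conjugate to an element of $B_0$.

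This rules out the Suzuki groups, which have one class of involutions. If $T={\rm L}_3(q)$ or ${\rm U}_3(q)$, let $U$ be a Sylow $p$-subgroup. A subgroup of $U$ meeting $Z(U)$ trivially is abelian, and it has order at most $q$ because non-central elements of $U$ have centralisers of order $q^2$. So both $A_0$ and $B_0$ contain transvections, and these are all conjugate, a contradiction.

Suppose $T={\rm L}_2(q)$. Write $\s^2=\xi q$ and $s+1=\s w$, so $\xi$ is negligible, and $w \preceq q^{1/4}$ since $s^4 \preceq q^3$. By Dickson's list, $A_0$ lies in a Borel subgroup or in ${\rm PGL}_2(q^{1/2})$, so $\gcd(|A_0|,q+1) \leqs 2$. As $|G|$ divides $|A|^2(s^2+1)$, it follows that $q+1$ divides a negligible multiple of $s^2+1$. However,
$$\xi w^2(q+1)-(s^2+1)=\xi w^2+2\s w-2$$
is positive and $\preceq q^{3/4}$, which is a contradiction.

In all the remaining cases $n \geqs 2k \geqs 4$. Write $f\Psi(q)=z(s^2+1)$, where $z$ is a positive integer. Then $z \preceq q^{n+k}/\s^2 \approx q^k \preceq \s$ and $2z \equiv f\Psi(q) \pmod{\s}$. Let $\Psi_0$ be the sum of the terms of $\Psi$ of degree less than $k$. The integer $2z-f\Psi_0(q)$ is $\preceq q^k$ in absolute value, and it is divisible by the $p$-power $\min\{\s,q^k\} \approx q^k$. Therefore $2z=fE(q)$, where $E=\Psi_0+\xi X^k$ and $\xi$ is negligible (possibly zero). Thus
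$$s^2+1=2\Psi(q)/E(q).$$

Write $\Psi=EF+E_1$ with $\deg E_1<\deg E$. The coefficients of $F$ and $E_1$ are negligible. So $2E_1(q)/E(q)=s^2+1-2F(q)$ is a rational number with negligible denominator, and it is $\preceq q^{-1}$ in absolute value. Hence it is zero, and $E_1=0$. (For Ree groups, all these polynomials lie in $\mathbb{Q}[X^2]$.) Now $F$ divides $\Psi$ and $F(0)=1$, so $\pm F$ is a product of cyclotomic polynomials, and we may assume that $F$ is fixed. We have
$$s^2=2F(q)-1, \qquad \deg F \geqs n.$$
View $2F-1$ as a polynomial in $X$, or in $X^2$ for Ree groups. It has degree at least $3$, and its reciprocal polynomial is Eisenstein at $2$, so its roots are distinct. By Siegel's theorem \cite{Siegel}, such a polynomial takes square values at only finitely many integers. This is the final contradiction.
\end{proof}

Together with Propositions \ref{p:I} and \ref{p:II}, this proves Theorem \ref{t:main1}.

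\section{Quadrangles of order $(q-1,q+1)$}\label{s:payne}

We now prove Theorem \ref{t:main2}. Let $(s,t)=(q-1,q+1)$, where $q=p^h$ and $p$ is a prime. Then $|\cP|=q^3$, $|\cL|=q^2(q+2)$ and $s+t=2q$.

We will need two consequences of a theorem of Guralnick \cite{Gur}. First, a transitive action of prime power degree of a nonabelian simple group other than ${\rm U}_4(2)$ is trivial or $2$-transitive. Second, if the degree is $2^d>1$, then the group is $A_{2^d}$, or ${\rm L}_2(2^d-1)$ with $2^d-1$ prime, in its natural action.

\begin{prop}\label{p:odd}
If $q$ is odd, then $q$ is bounded.
\end{prop}

\begin{proof}
Here $\gcd(s,t)=2$. Suppose $N$ is an abelian minimal normal subgroup of $G$, and define $a$, $b$ and $\nu$ as in Section \ref{s:normal}. Then $N$ is a $p$-group and $a=1$, so $b \geqs 3$ by Lemma \ref{l:quot}(iv). Evaluating the quadratic form $MM^{\top}$ at the characteristic vector of $x^N$ gives
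$$b(t+1)|x^N| \leqs (s+t)|x^N|+(st+1)|x^N|^2/|\cP|,$$
so $\nu \geqs q(q+2-2q/b)>q^2/3$. As $\nu$ is a $p$-power dividing $|\cL|$, we get $\nu=q^2$, and $N$ has $q+2$ orbits on lines. Every $g \in N$ fixes a line, since $\theta(g)>0$ and $a=1$. So $N$ is the union of $q+2$ subgroups of index $q^2$, which is absurd.

Thus $\Fit(G)=1$ and Lemma \ref{l:socle} applies. The $T_i$ are subnormal in $G$, so their orbits on points have $p$-power length. For large $q$, each $T_i$ is therefore trivial or $2$-transitive on $\Omega_i=x^{T_i}$. In particular, $(T_i)_x$ is self-normalising in $T_i$, so $S_x=\prod_i(T_i)_x$ and we may identify $x^S$ with $\prod_i\Omega_i$.

Since $|G:S|$ is negligible, $\ell$ contains a second point $y$ of $x^S$. Let $I$ be the set of coordinates in which $x$ and $y$ differ. By $2$-transitivity, any two points of $x^S$ that differ in exactly these coordinates are collinear. Let $y'$ differ from $x$ in exactly the coordinates in $I$. As $|\Omega_i| \geqs 5$ for $i \in I$, some point $z$ differs in this way from each of $x$, $y$ and $y'$. There are no triangles, so $z \in \ell$, and then $y' \in \ell$. It follows that $S_x$ fixes $\ell$, so $t+1 \leqs |G:S|$. This is false for large $q$.
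\end{proof}

\begin{prop}\label{p:even}
If $q$ is even, then $q$ is bounded.
\end{prop}

\begin{proof}
Let $r$ be the largest prime divisor of $\Phi_{2h-2}(2)$, where $\Phi_m$ is the $m$-th cyclotomic polynomial. By a theorem of Stewart \cite{Stewart}, $r/h \to \infty$ as $h \to \infty$. In particular, for large $h$ the order of $2$ modulo $r$ is $2h-2$, so $(s,t) \equiv (-3,-1) \pmod{r}$.

Let $R$ be a Sylow $r$-subgroup of $C$, and let $P>R$ be a Sylow $r$-subgroup of $A$, which is also a Sylow subgroup of $G$. Let $\phi$ be the number of points fixed by $P$. Now $\Fix(R)$ is a subquadrangle of order $(s',t') \equiv (-3,-1) \pmod{r}$, and an element $g \in N_P(R) \setminus R$ fixes none of its flags. By Lemma \ref{l:proj}, the value of $\theta(g)$ on this subquadrangle is $(s'+1)(t'+1)$. Each fixed point contributes $t'+1$ to this value, so $\phi \leqs s'+1 \leqs q$.

We claim that $\phi$ is a power of $2$. Choose an unrefinable chain $A=H_0<H_1<\cdots<H_m=G$. Then $\phi=|N_G(P):N_A(P)|=\prod_i\phi_i$, where $\phi_i=|N_{H_i}(P):N_{H_{i-1}}(P)|$ is the number of fixed points of $P$ in the action of $H_i$ on the cosets of $H_{i-1}$. This action is primitive, of degree dividing $2^{3h}$. If it is affine, then the fixed points of $P$ form a subspace and $\phi_i$ is a power of $2$.

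Otherwise, by the O'Nan--Scott theorem, the socle of the induced group is a power $K^e$ of a simple group, in product action on $\Omega^e$. Here $|\Omega|=2^d \geqs 8$ and $K=A_{2^d}$ or ${\rm L}_2(2^d-1)$. Since $e \leqs h<r$ and $|{\rm Out}(K)|=2$, the group $P$ induces a Sylow $r$-subgroup of $K^e$. If $K=A_{2^d}$ then $|K| \leqs 2^{O(h\log h)}$ by Lemma \ref{l:chain}, so $2^d=O(h)<r$ and $P$ acts trivially. If $K={\rm L}_2(2^d-1)$, then a Sylow $r$-subgroup of $K$ fixes $1$, $2$ or $2^d$ points of $\Omega$. This proves the claim.

So $\phi=2^j$ with $0 \leqs j \leqs h$. Since $\phi \equiv |\cP|=2^{3h} \pmod{r}$, it follows that $2h-2$ divides $3h-j$. But $2h-2<3h-j<4h-4$ if $h>4$, a contradiction.
\end{proof}

Theorem \ref{t:main2} follows from Propositions \ref{p:odd} and \ref{p:even}. There are only finitely many quadrangles of any given order, so Theorems \ref{t:main1} and \ref{t:main2} imply Corollary \ref{c:main}.

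\end{document}
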